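\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage{mathrsfs}

\numberwithin{equation}{section}

\newtheorem{Th}{Theorem}[section]
\newtheorem{Cor}[Th]{Corollary}
\newtheorem{Lem}[Th]{Lemma}
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Claim}[Th]{Claim}

\def\aut#1{\mathrm{Aut}(#1)}
\def\saut#1{\mathrm{SAut}(#1)}
\def\out#1{\mathrm{Out}(#1)}
\def\str#1{\langle#1\rangle}
\def\inv{^{-1}}
\def\Z{\mathbf Z}
\def\cB{\mathscr B}
\def\cC{\mathscr C}
\def\cL{\mathscr L}
\def\cX{\mathscr X}
\def\cZ{\mathscr Z}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title[Homomorphisms between automorphism groups]
{On homomorphisms between the automorphism groups of free groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the homomorphisms from $\aut{F_n}$ and from $\out{F_n}$ to
$\out{F_m}$ for $n \ge 7$ and $m \le 2^{n-2}-2$. The classification fails
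for $m=2^n-2$. We also give a local description of all homomorphisms between
the finitary automorphism groups of free groups of infinite rank.
\end{abstract}

\maketitle

\section*{Introduction}

Let $F_n$ be a free group of rank $n$. Dyer and Formanek \cite{DFo} showed
that $\aut{F_n}$ is a complete group for $n \ge 2$. Completeness of
$\out{F_n}$ for $n \ge 3$ is due to Khramtsov \cite{Khr}, with a second proof
by Bridson and Vogtmann \cite{BV1}; see \cite{FH,HW} for subgroups of finite
index. Tolstykh carried the first theorem over to all infinite ranks
\cite{To1} and the second to countable rank \cite{To2}. The central step in
\cite{To2} is to control the finitary automorphisms, which form a direct
limit of the groups $\aut{F_n}$.

Behind these theorems lies the wider problem of describing all homomorphisms
between such groups (see \cite{BV3}). Bridson and Vogtmann proved that a
homomorphism $\out{F_n} \to \out{F_m}$ has image of order at most two when
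$m<n$ and $n\ge 3$ \cite{BV2}, and when $n<m \le 2n-2$ and $n>8$ \cite{BV4}.
Kielak \cite{Ki} reached the same conclusion for $n \ge 6$ and
$n \ne m<\binom n2$. We know of no earlier result for arbitrary homomorphisms
that goes beyond a quadratic range. On the other hand, $\out{F_n}$ embeds in
$\out{F_m}$ for $m=q^n(n-1)+1$ with $q$ coprime to $n-1$ \cite{BoPu,BV4}.

The group $\aut{F_n}$ admits many homomorphisms already in the linear range.
Suppose that
\begin{equation*}
F=B * F^{(1)} * \cdots * F^{(r)},
\end{equation*}
where $r \ge 0$ and each $F^{(i)}$ is identified with $F_n$. Then every
$\varphi \in \aut{F_n}$ defines an automorphism
$\delta(\varphi)=\mathrm{id}_B * \varphi * \cdots * \varphi$ of $F$. We call
$\delta$ a {\it diagonal} homomorphism of {\it multiplicity} $r$. We use the
same words for its composition with $\aut F \to \out F$, and for restrictions
to the subgroup $\saut{F_n}$ of automorphisms of determinant one.

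Our main result, Theorem \ref{Main}, is that {\it for $n \ge 7$ and
$m \le 2^{n-2}-2$ every homomorphism $\saut{F_n} \to \out{F_m}$ is diagonal}.
More generally, for arbitrary finite $m$, a homomorphism is diagonal as soon
as the image of a Nielsen automorphism acts unipotently on the abelianization
of $F_m$. It follows that in the above range a homomorphism
$\out{F_n} \to \out{F_m}$ either has image of order at most two, or is
induced by an isomorphism $F_n \to F_m$.

The range is optimal up to a factor of about four. Indeed, $\out{F_n}$ acts,
through $\mathrm{GL}_n(\Z/2)$, on the graph whose two vertices are joined by
one edge for each nonzero vector of $(\Z/2)^n$. This graph has rank $2^n-2$,
and the image of $\saut{F_n}$ is finite and nontrivial. We do not determine
the exact threshold.

In infinite rank no restriction is needed. We show that a homomorphism
between two groups of finitary automorphisms is diagonal on every standard
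subgroup $\saut{F_n}$, with one and the same finite multiplicity.

The proof rests on two theories of Bestvina, Feighn and Handel: attracting
laminations \cite{BFH1} and the Kolchin type theorem \cite{BFH2}. Three
further ideas are borrowed. The conjugacy relation \eqref{Gersten}, and its
use to kill translation lengths, come from Gersten \cite{Ge2} (see also
\cite{Br}). Claim \ref{SameGroups} is a version of a result of Guirardel and
Horbez \cite{GH} on maximal invariant splittings. The use of twists to force
compatibility of splittings appears in the work of Horbez and Wade \cite{HW}.

In Section 1 we show that certain free groups of Nielsen automorphisms are
sent to unipotent groups of polynomial growth. This is the only place where
the size of $m$ matters. In Section 2 we prove that such a group acts by
twisting the edges of a canonical free splitting. In Section 3 we put these
splittings together and read off the decomposition of the target group.

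\section{Nielsen automorphisms}

Throughout the paper $n \ge 7$, $\Gamma=\saut{F_n}$, and
$\cX=\{x_1,\ldots,x_n\}$ is a basis of $F_n$. Elements of
$\cX \cup \cX\inv$ are called {\it letters}, and subgroups generated by
subsets of $\cX$ {\it coordinate factors}. A coordinate factor {\it avoids}
the letters it does not contain.

Let $h$ be a letter and let $w$ lie in a coordinate factor avoiding $h$. We
write $\lambda_h(w)$ for the automorphism which takes $h$ to $hw$ and fixes
the letters other than $h^{\pm1}$. When $w$ is a letter, this is a {\it
Nielsen automorphism}. The Nielsen automorphisms generate $\Gamma$
\cite{Ge1} and are all conjugate in $\Gamma$.

If $A$ is a coordinate factor avoiding $h$, then $\lambda_h : A \to \Gamma$
is an injective homomorphism, and
\begin{equation} \label{Hol}
\sigma \lambda_h(w) \sigma\inv=\lambda_h(\sigma w) \qquad (\sigma \in \aut A),
\end{equation}
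where $\sigma$ is extended by the identity on the other letters. If $A$ also
avoids a letter $k \ne h$ (possibly $k=h\inv$), then $\lambda_h(A)$ and
$\lambda_k(A)$ commute.

\begin{Lem} \label{Dimension}
Let $\pi : \Gamma \to \mathrm{GL}_m(\mathbf C)$ be a representation. Put the
abelian group generated by the $\lambda_{x_i}(x_n)$, $i<n$, in triangular
form, and let $\chi_1,\ldots,\chi_m$ be the characters on the diagonal. If
the images of the Nielsen automorphisms are not unipotent, then at least
$2^{n-2}-1$ of these characters are nontrivial.
\end{Lem}

\begin{proof}
There is $q \ge 1$ such that the $q$-th power of a Nielsen automorphism has
trace $\alpha \ne m$. For $\mathbf k \in \Z^{n-1}$ put
$$
t(\mathbf k)=\prod_{i<n} \lambda_{x_i}(x_n)^{qk_i}, \qquad
f(\mathbf k)=\operatorname{tr} \pi(t(\mathbf k))=\sum_j \chi_j(t(\mathbf k)).
$$
Let $p$ be the number of nontrivial $\chi_j$. For any constant $\beta$, every
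matrix with entries $f(\mathbf k-\mathbf k')-\beta$ has rank at most $p+1$.

If $k_i=k_j$ with $i \ne j$, then $t(\mathbf k)$ fixes $x_jx_i\inv$. Hence
$t(\mathbf k)$ is conjugate, by a Nielsen automorphism, to the element
obtained by replacing $k_j$ with $0$. It follows that for
$\mathbf k \in \{0,1,-1\}^{n-1}$ the conjugacy class of $t(\mathbf k)$ in
$\Gamma$ depends only on the set of nonzero entries of $\mathbf k$. Thus
$f(\mathbf k)=\alpha$ if exactly one of $1,-1$ occurs in $\mathbf k$, and
$f(\mathbf k)$ has a constant value $\beta$ if both occur.

If $\alpha=\beta$, let $\mathbf k,\mathbf k'$ run over $\{0,1\}^{n-1}$. Our
matrix is then $m-\alpha$ times the identity matrix of size $2^{n-1}$. If
$\alpha \ne \beta$, take $\mathbf k=(1,\mathbf a)$ and
$\mathbf k'=(0,\mathbf a')$ with $\mathbf a,\mathbf a' \in \{0,1\}^{n-2}$.
The entry is $\alpha-\beta$ when $\mathbf a' \le \mathbf a$ coordinatewise,
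and $0$ otherwise, so the matrix is triangular and invertible. In both cases
$p+1 \ge 2^{n-2}$.
\end{proof}

Let $F$ be a free group of finite rank $m$. We call a homomorphism
$\rho : \Gamma \to \out F$ {\it unipotent} if the images of the Nielsen
automorphisms act unipotently on $H_1(F)$. By Lemma \ref{Dimension}, every
homomorphism is unipotent when $m \le 2^{n-2}-2$. As in \cite{BFH2}, a
subgroup of $\out F$ is {\it UPG} if each of its elements has polynomial
growth and acts unipotently on $H_1(F)$.

We need the following facts from \cite[\S\S3.1, 3.3]{BFH1}. Every
$\varphi \in \out F$ has a finite set $\cL(\varphi)$ of attracting
laminations. This set does not change under positive powers, and it is empty
exactly when $\varphi$ has polynomial growth. For an attracting lamination
$\Lambda$, the logarithm of the expansion factor is a homomorphism
$\mu_\Lambda$ from the stabilizer of $\Lambda$ to $\mathbf R$, and
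$\mu_\Lambda(\psi) \ne 0$ if and only if
$\Lambda \in \cL(\psi) \cup \cL(\psi\inv)$. Both $\cL$ and $\mu$ are natural
with respect to conjugation.

\begin{Lem} \label{UPG}
Let $\rho : \Gamma \to \out F$ be unipotent, and let $A$ be a coordinate
factor of rank at most $n-3$ avoiding $h$. Then $\rho(\lambda_h(A))$ is UPG.
\end{Lem}

\begin{proof}
Take $w \in A$ and distinct $b,c \in \cX$ outside $A \cup \{h^{\pm1}\}$. The
elements $a=\lambda_h(w)$ and $t=\lambda_b(w)\lambda_c(w^2)$ commute, and
\begin{equation} \label{Gersten}
\lambda_h(b)\inv\, t\, \lambda_h(b)=at, \qquad
\lambda_h(c)\inv\, t\, \lambda_h(c)=a^2t.
\end{equation}
Let $\cL$ be the finite set of attracting laminations of the images of
$a,t,at,a^2t$ and of their inverses. Both $\rho(a)$ and $\rho(t)$ permute
$\cL$, so for some $q\ge1$ their $q$-th powers fix it pointwise. Consider the
vectors
$$
\mathbf a=(\mu_\Lambda(\rho(a)^q))_{\Lambda \in \cL}, \qquad
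\mathbf t=(\mu_\Lambda(\rho(t)^q))_{\Lambda \in \cL}.
$$
For $j=0,1,2$, the nonzero coordinates of $\mathbf t+j\mathbf a$ are the
logarithms of the expansion factors of $\rho(a^jt)^q$ on all laminations of
this element and of its inverse. By \eqref{Gersten} the three vectors have
the same Euclidean norm. Hence $\mathbf a=0$, and $\rho(a)$ has polynomial
growth.

So all elements of the image of $\lambda_h(A)$ in $\mathrm{GL}_m(\Z)$ have
spectral radius one, and only finitely many characteristic polynomials occur
among them. This image is generated by unipotent matrices, so its Zariski
closure is connected. The characteristic polynomial is therefore constant on
it, and all its elements are unipotent.
\end{proof}

\section{Twisted half-spaces}

In this section $F$ is a free group of finite rank $m \ge 2$. We identify $F$
with its group of inner automorphisms, so that $\Phi g \Phi\inv=\Phi(g)$ for
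$\Phi \in \aut F$. Preimages in $\aut F$ of an outer automorphism are called
its {\it lifts}.

A {\it splitting} is a minimal simplicial $F$-tree with trivial edge
stabilizers, without inversions and without vertices of valence two. A point
is the trivial splitting. Edges are oriented, $o(e)$ is the origin of $e$,
and $G_v$ is the stabilizer of a vertex $v$. An edge $e$ divides the boundary
$\partial F$ into two nonempty clopen sets. The one towards which $e$ points
is the {\it half-space} $Z_e$. For every vertex $v$,
\begin{equation} \label{Partition}
\partial F=\partial G_v \sqcup \bigsqcup_{o(e)=v} Z_e.
\end{equation}
By compactness, a closed set which meets infinitely many of these $Z_e$ also
meets $\partial G_v$.

Half-spaces $Y,Z$, possibly of different splittings, {\it cross} if each of
$Y$, $\partial F \setminus Y$ meets each of $Z$, $\partial F \setminus Z$.
Only finitely many $F$-translates of $Y$ cross $Z$: each clopen set is
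determined by a finite subtree of a Cayley tree, and disjoint subtrees give
sets that do not cross. A splitting is determined by its half-spaces and has
at most $3m-3$ orbits of unoriented edges. Conversely, an $F$-invariant
family of pairwise non-crossing half-spaces, closed under complements, is the
family of half-spaces of a splitting \cite{ScSw}. Accordingly, we identify
edges with their half-spaces. A splitting $S'$ {\it refines} $S$ if it has
all the edges of $S$; then $S$ is obtained from $S'$ by collapsing the other
edges. If an outer automorphism preserves $S$, all its lifts act on $S$.

The Kolchin type theorem \cite{BFH2} implies that {\it a finitely generated
UPG subgroup of $\out F$ preserves a nontrivial splitting}. We shall also use
Serre's lemma \cite[I.6.5]{Se}: a group generated by $g_1,\ldots,g_k$ and
acting on a tree has a fixed point, provided that each $g_i$ and each
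$g_ig_j$ has one.

\begin{Lem} \label{NoPerm}
{\rm (i)} Let an automorphism of a finite connected graph act trivially on
the first homology and fix all vertices of valence one. If the graph is a
circle, assume also that some vertex is fixed. Then the automorphism is the
identity.

{\rm (ii)} If $\varphi \in \out F$ is unipotent on $H_1(F)$ and preserves a
splitting $S$, then $\varphi$ acts as the identity on the graph $S/F$.
\end{Lem}

\begin{proof}
(i) is well known. For (ii), consider the exact sequence
\begin{equation} \label{Homology}
0 \to \bigoplus_{v \in S/F} H_1(G_v) \to H_1(F) \to H_1(S/F) \to 0.
\end{equation}
A unipotent map cannot permute nonzero summands nontrivially. So $\varphi$
fixes every vertex with $G_v \ne 1$, in particular every vertex of $S/F$ of
valence at most two. On $H_1(S/F)$ it is unipotent and of finite order, hence
trivial. Now apply (i).
\end{proof}

For the rest of the section we fix a free group $A$ of finite rank at least
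three, a subgroup $\Sigma$ of finite index in $\aut A$, and a homomorphism
$$
\rho : A \rtimes \Sigma \to \out F
$$
such that $\rho(A)$ is UPG. A {\it section} is a homomorphism
$A \to \aut F$ which lifts $\rho|_A$. An {\it $A$-splitting} is a splitting
preserved by $\rho(A)$, and its half-spaces are called {\it invariant}. By
Lemma \ref{NoPerm}, each invariant half-space $Z$ is preserved by a unique
section $s_Z$. We call such sections {\it edge sections}. An $A$-splitting is
{\it maximal} if no other $A$-splitting refines it. Every $A$-splitting has a
maximal refinement, and maximal $A$-splittings are nontrivial by the Kolchin
type theorem.

\begin{Lem} \label{Sections}
{\rm (i)} Sections which agree on a subgroup of finite index are equal.

{\rm (ii)} If invariant half-spaces $Y$ and $Z$ cross, then $s_Y=s_Z$.

{\rm (iii)} There are finitely many $F$-conjugacy classes of edge sections.

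{\rm (iv)} Every edge section has a fixed point in every $A$-splitting.
\end{Lem}

\begin{proof}
(i) Suppose that $s(a)^q=s'(a)^q$. Both $s(a)$ and $s'(a)$ act unipotently on
the rational Lie algebra of each free nilpotent quotient of $F$. A unipotent
map has only one unipotent $q$-th root, so $s(a)$ and $s'(a)$ agree on these
quotients. It remains to recall that $F$ is residually nilpotent.

(ii) The group $s_Z(A)$ permutes the finitely many translates of $Y$ which
cross $Z$. So a subgroup of finite index preserves $Y$, and (i) applies.

(iii) By (ii), the orbits of half-spaces with pairwise non-conjugate sections
are edge orbits of a single splitting.

(iv) If $Z$ crosses an edge of the $A$-splitting $S$, then $s_Z$ fixes that
edge by (ii). Otherwise $Z$ is an edge of an $A$-splitting refining $S$, and
$s_Z$ fixes its image in $S$.
\end{proof}

We call an invariant half-space $Z$ {\it twisted} if
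$\partial F \setminus Z$ is not the union of two disjoint nonempty closed
$s_Z(A)$-invariant sets. An $A$-splitting is {\it normal} if its vertices $v$
can be given sections $s_v$ so that
\begin{itemize}
\item[(N1)] $s_v(A)$ fixes $v$ and centralizes $G_v$;
\item[(N2)] if $o(e)=v$, then $s_e(a)=\theta_e(a)s_v(a)$ for all $a \in A$,
where the homomorphism $\theta_e : A \to G_v$ is trivial or has nonabelian
image;
\item[(N3)] if $\theta_e$ is nontrivial, no other edge with origin $o(e)$
has section $s_e$.
\end{itemize}

\begin{Lem} \label{Twisted}
{\rm (i)} A twisted half-space crosses no invariant half-space. In
particular, it is an edge of every maximal $A$-splitting.

{\rm (ii)} An edge $e$ of a normal $A$-splitting is twisted if and only if
$\theta_e$ is nontrivial. In this case $\theta_e$ depends only on the
half-space $Z_e$ and on $\rho|_A$.

{\rm (iii)} If a nontrivial normal $A$-splitting has no twisted edges, then
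$\rho(A)=1$.
\end{Lem}

\begin{proof}
(i) If $Y$ crosses $Z$, then $s_Y=s_Z$, and $Y$ cuts the complement of $Z$
into two nonempty closed invariant sets.

(ii) Let $v=o(e)$. Suppose that $\theta_e$ is trivial. If $G_v=1$, there are
at least two other edges with origin $v$, and they have section $s_e$. If
$G_v \ne 1$, the same holds for the edges $ge$, $1 \ne g \in G_v$. So $e$ is
not twisted.

Suppose that $\theta_e$ is nontrivial, and let $L \subseteq \partial G_v$ be
the limit set of $\theta_e(A)$. We show that every nonempty closed
$s_e(A)$-invariant set $C$ disjoint from $Z_e$ contains $L$. If $C$ meets
$Z_{e'}$, where $o(e')=v$, then $C$ meets the half-spaces of all edges in the
$s_e(A)$-orbit of $e'$. This orbit is infinite by (N3) and Lemma
\ref{Sections}(i). So $C$ meets $\partial G_v$ in any case, by
\eqref{Partition}. Now $s_e(a)$ acts on $\partial G_v$ as $\theta_e(a)$. The
limit set of a nonabelian subgroup lies in every nonempty closed set
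invariant under that subgroup, whence $L \subseteq C$.

Thus $e$ is twisted, and $L$ is the least nonempty closed $s_e(A)$-invariant
set disjoint from $Z_e$. Finally, $\theta_e(a)$ is the only element of $F$
which acts on $L$ as $s_e(a)$.

(iii) In this case all $s_v$ and $s_e$ coincide. An automorphism acting
trivially on a nontrivial splitting is the identity.
\end{proof}

\begin{Prop} \label{MaxNormal}
Every maximal $A$-splitting is normal.
\end{Prop}

\begin{proof}
We argue by induction on the rank of $F$. Let $S$ be a maximal $A$-splitting.
Maximality will be used in the following form.
\begin{itemize}
\item[$(*)$] Let $v$ be a vertex of $S$. There is no nontrivial minimal
$G_v$-tree $T$ with trivial edge stabilizers such that the action extends to
the group of lifts of $\rho(A)$ fixing $v$, and each $s_e(A)$ with $o(e)=v$
has a fixed point in $T$.
\end{itemize}
Indeed, given such a tree, we could replace $v$ by $T$, attach each $e$ at a
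fixed point of $s_e(A)$, and extend equivariantly. This would give a finer
$A$-splitting.

\begin{Claim} \label{SameGroups}
All maximal $A$-splittings have the same nontrivial vertex stabilizers.
\end{Claim}

\begin{proof}
It suffices to show that $G_v$ has a fixed point in every $A$-splitting $S'$.
If not, let $T \subseteq S'$ be its minimal subtree. The lifts fixing $v$
normalize $G_v$, and so preserve $T$. By Lemma \ref{Sections}(iv), each
$s_e(A)$ with $o(e)=v$ fixes a point of $S'$, and hence its projection to
$T$. This contradicts $(*)$.
\end{proof}

\begin{Claim} \label{Stable}
There is a subgroup $\Sigma_1$ of finite index in $\Sigma$ with the following
property. For every edge $e$ of $S$ with $G_{o(e)} \ne 1$ and every
$\sigma \in \Sigma_1$, some lift $\tilde\sigma$ of $\rho(\sigma)$ normalizes
$G_{o(e)}$ and satisfies
$$
\tilde\sigma s_e(a) \tilde\sigma\inv=s_e(\sigma a) \qquad (a \in A).
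$$
\end{Claim}

\begin{proof}
Consider the pairs $(G_v,s)$ where $G_v \ne 1$ and $s$ is an edge section, of
any $A$-splitting, which normalizes $G_v$, that is, fixes $v$. By Claim
\ref{SameGroups}, $\Sigma$ acts on the set of $F$-conjugacy classes of such
pairs. It is enough to see that this set is finite. By Lemma
\ref{Sections}(iii) we may fix $s$. If $s$ fixes more than one vertex of $S$,
then each fixed vertex lies on an edge with section $s$. If $e$ and $ge$ both
have section $s$, then $g$ centralizes $s(A)$. So the fixed vertices fall
into finitely many orbits of the centralizer of $s(A)$ in $F$, as required.
\end{proof}

We now define the sections $s_v$. Note that a homomorphism $A \to \Z$ with
$\Sigma_1$-invariant kernel is trivial, since no nonzero element of
$H^1(A;\Z)$ has a finite orbit under $\aut A$.

If $G_v=1$, all edges at $v$ have the same section, which we take for $s_v$.

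Let $G_v$ be infinite cyclic. By unipotence, the lifts of $\rho(A)$ fixing
$v$ centralize $G_v$. So the sections of two edges $e,e'$ at $v$ differ by a
homomorphism $\theta : A \to G_v$. The lifts given by Claim \ref{Stable} for
$e$ and for $e'$ differ by an element of $G_v$, so either of them serves for
both edges. Hence $\ker\theta$ is $\Sigma_1$-invariant and $\theta$ is
trivial. Again we take for $s_v$ the common section of the edges at $v$.

Let $G_v$ be nonabelian. It is a proper free factor of $F$, and restriction
gives a homomorphism $A \rtimes \Sigma_1 \to \out{G_v}$ under which $A$ has
UPG image. Suppose that this image is nontrivial. By induction and Lemma
\ref{Twisted}, the twisted half-spaces for $G_v$ and their complements form a
nontrivial splitting $T$ of $G_v$. Being defined in terms of the action of
$A$ only, $T$ is preserved by $A \rtimes \Sigma_1$.

Let $o(e)=v$, let $x$ be a primitive element of $A$, and extend it to a basis
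$x,b,c,\ldots$ of $A$. For some $q\ge1$ the automorphism $\sigma$ with
$b \mapsto bx^q$, $c \mapsto cx^{2q}$, fixing the rest of the basis, lies in
$\Sigma_1$. Put $t=\tilde\sigma$ and $a=s_e(x^q)$. Then $t$ commutes with
$a$, and as in \eqref{Gersten},
$$
s_e(b)\inv\, t\, s_e(b)=at, \qquad s_e(c)\inv\, t\, s_e(c)=a^2t.
$$
If $a$ were hyperbolic on $T$, then $a$ and $t$ would translate its axis by
amounts $\alpha \ne 0$ and $\tau$ with
$|\tau|=|\tau+\alpha|=|\tau+2\alpha|$, which is absurd. So $s_e(x)$ has a
fixed point for every primitive $x$. By Serre's lemma $s_e(A)$ has a fixed
point in $T$, contrary to $(*)$.

Thus $A$ has trivial image in $\out{G_v}$, and each $\rho(a)$ has a unique
lift $s_v(a)$ centralizing $G_v$. This defines $s_v$ and the homomorphisms
$\theta_e$. By uniqueness and Claim \ref{Stable},
$\theta_e(\sigma a)=\tilde\sigma(\theta_e(a))$ for $\sigma \in \Sigma_1$.
Hence $\ker\theta_e$ is $\Sigma_1$-invariant, and the image of $\theta_e$
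cannot be infinite cyclic. We have proved (N1) and (N2).

For (N3), let $\theta_e$ be nontrivial and let $e' \ne e$ have the same
origin $v$ and the same section. If $e'=ge$ with $g \in G_v$, then $g$
centralizes the nonabelian group $\theta_e(A)$, which is impossible.
Otherwise we can equivariantly identify short initial segments of $e$ and
$e'$. This adds the invariant half-space $Z_e \cup Z_{e'}$ to $S$, contrary
to maximality.
\end{proof}

By Lemma \ref{Twisted} and Proposition \ref{MaxNormal}, every twisted
half-space $Z$ comes with a homomorphism $\theta_Z : A \to F$, and these data
depend on $\rho|_A$ only. They are therefore {\it natural} in the following
sense. Let $(A',\rho')$ be a second pair of the same kind, let
$\alpha : A \to A'$ be an isomorphism, and let the class of
$\Phi \in \aut F$ conjugate $\rho(a)$ to $\rho'(\alpha a)$ for all $a \in A$.
Then $\Phi$ takes twisted half-spaces to twisted half-spaces, and
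\begin{equation} \label{Natural}
\theta_{\Phi Z}(\alpha a)=\Phi(\theta_Z(a)).
\end{equation}

\begin{Cor} \label{Canonical}
{\rm (i)} The twisted half-spaces and their complements form a normal
$A$-splitting.

{\rm (ii)} If a twisted half-space $Z$ is an edge of an $A$-splitting, then
$\theta_Z(A)$ fixes the origin of this edge.
\end{Cor}

\begin{proof}
(i) In a maximal $A$-splitting, collapse the edges neither of whose
orientations is twisted. The vertices and edges of a collapsed subtree have a
common section, which centralizes the stabilizer of the subtree. This gives
(N1) and (N2). If $e$ is twisted and another edge $e'$ has the same origin
$u$ and the same section, then $Z_{e'}$ is an invariant clopen subset of
$\partial F \setminus Z_e$ missing $\partial G_u \ne \varnothing$. This is
impossible, so (N3) holds.

(ii) The statement holds in a maximal refinement, and survives collapsing.
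\end{proof}

\section{Description of homomorphisms}

Let $F$ be a nonabelian free group of finite rank and let
$\rho : \Gamma \to \out F$ be unipotent. Let $h$ be a letter and $A$ a
coordinate factor of rank three or four avoiding $h$. By \eqref{Hol} and
Lemma \ref{UPG}, Section 2 applies to the restriction of $\rho$ to
$\lambda_h(A) \rtimes \saut A$. We identify $\lambda_h(A)$ with $A$ when $h$
is understood, and write $S(h,A)$ for the splitting of Corollary
\ref{Canonical}(i).

Let $Z$ be one of its twisted edges. The group $\rho(\saut A)$ preserves
$S(h,A)$ and is generated by elements unipotent on $H_1(F)$. By Lemma
\ref{NoPerm} and \eqref{Natural}, for each $\sigma \in \saut A$ there is a
unique lift $\sigma_Z$ of $\rho(\sigma)$ preserving $Z$, and
\begin{equation} \label{Equivariant}
\sigma_Z(\theta_Z(a))=\theta_Z(\sigma a) \qquad (a \in A).
\end{equation}

\begin{Lem} \label{Independent}
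{\rm (i)} The homomorphisms $\theta_Z$ are injective.

{\rm (ii)} Let $A_0<A$ be coordinate factors of ranks three and four avoiding
$h$. Then $\lambda_h(A_0)$ and $\lambda_h(A)$ have the same twisted
half-spaces, and the homomorphisms $\theta_Z$ for $A_0$ are the restrictions
of those for $A$.
\end{Lem}

\begin{proof}
(i) By \eqref{Equivariant}, the abelianization of the nontrivial free group
$\theta_Z(A)$ is a torsion-free quotient of $H_1(A)$ by a subgroup invariant
under $\saut A$. This subgroup must be zero. So $\theta_Z(A)$ has the same
rank as $A$, and (i) follows from the Hopf property.

(ii) We first check that $S(h,A)$ is normal as an $A_0$-splitting. In view of
(i), only (N3) needs proof. Let twisted edges $e,e'$ have the same origin,
and let $\theta_e=\theta_{e'}$ on $A_0$. Write $A_0=\str{x,b,c}$ and
$A=A_0 * \str y$, and put $\sigma=\lambda_x(y)$. By \eqref{Equivariant}, the
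lifts $\sigma_e$ and $\sigma_{e'}$ both fix the nonabelian group
$\theta_e(\str{b,c})$ pointwise, so they are equal. Applying them to
$\theta_e(x)$ we get $\theta_e(xy)=\theta_{e'}(xy)$. Hence
$\theta_e=\theta_{e'}$ on $A$, and $e=e'$.

By Lemma \ref{Twisted}(ii), an edge of $S(h,A)$ is twisted for $A$ if and
only if it is twisted for $A_0$, and the homomorphisms agree. In particular,
$S(h,A_0)$ refines $S(h,A)$.

Suppose that a twisted edge $Z$ of $S(h,A_0)$, with origin $u_0$, collapses
to a vertex $u$ of $S(h,A)$. The sections $s_{u_0}$ and $s_u|_{A_0}$ both
centralize the nonabelian group $G_{u_0} \le G_u$, so they are equal. Hence,
for $1 \ne a \in A_0$, the automorphism $s_Z(a)$ acts on $\partial G_u$ as
$\theta_Z(a)$. The former preserves $Z$, while the latter moves $Z$ off
itself. Therefore $Z$ misses $\partial G_u$. It follows that $Z$ is a finite
union of half-spaces $Z_e$ of $S(h,A)$ with $o(e)=u$. There are at least two
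of them, since $Z$ is not an edge of $S(h,A)$. They are permuted by
$s_Z(A_0)$, so by Lemma \ref{Sections}(i) all of them have the $A_0$-section
$s_Z \ne s_u|_{A_0}$. This contradicts (N3).
\end{proof}

Thus the set $\cZ_h$ of twisted half-spaces and the splitting $S_h=S(h,A)$
depend only on $h$. Moreover, for $Z \in \cZ_h$ the element $\theta_Z(y)$ is
well defined for every letter $y \ne h^{\pm1}$.

Let $h \ne k$ be letters and let $A$, of rank three, avoid both. Since
$\lambda_h(A)$ commutes with $\lambda_k(A)$, its image preserves $S_k$. By
Lemma \ref{Twisted}(i), edges of $S_h$ do not cross edges of $S_k$. Hence the
edges of all the $S_h$ together form a splitting $S$. For a vertex $v$ of $S$
we denote by $v_k$ its image in $S_k$. Corollary \ref{Canonical}(ii), applied
to the common refinement of $S_h$ and $S_k$, shows that
\begin{equation} \label{Origin}
\theta_Z(A) \text{ fixes } v_k, \text{ if } Z \in \cZ_h,\ v=o(Z),
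\text{ and } A \text{ avoids } h \text{ and } k.
\end{equation}
This also holds for $k=h$.

\begin{Lem} \label{Petal}
Let $Z \in \cZ_h$, let $v$ be its origin in $S$, let $k \ne h^{\pm1}$ be a
letter, and put $g=\theta_Z(k)$ and $u=v_k$.

{\rm (i)} If $A$ is a coordinate factor of rank three avoiding $h$ and $k$,
then the section $s_u$ of $\lambda_k(A)$ satisfies
$s_u(w)(g)=g\,\theta_Z(w)$ for all $w \in A$.

{\rm (ii)} The path in $S$ from $v$ to $g\inv v$ contains exactly one edge of
$S_k$, exactly one edge of $S_{k\inv}$ {\rm(}possibly the same one{\rm)}, and
no edge of any other $S_l$.

{\rm (iii)} The first edge $e$ of this path belongs to $\cZ_k$, and its
reverse does not. Moreover, $\theta_e=\theta_Z$ on the letters other than
$h^{\pm1},k^{\pm1}$.
\end{Lem}

\begin{proof}
(i) Apply \eqref{Equivariant} to the factor $A * \str k$ and to
$\sigma=\lambda_k(w)$. The lift $\sigma_Z$ centralizes $\theta_Z(A)$ and
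takes $g$ to $g\theta_Z(w)$. By \eqref{Origin}, $\theta_Z(A) \le G_u$, so the
lift $s_u(w)$ also centralizes this nonabelian group. Hence
$\sigma_Z=s_u(w)$.

(ii), (iii) Let $l \ne k^{\pm1}$. By \eqref{Origin}, applied to a factor
which contains $k$ and avoids $h$ and $l$, the element $g$ fixes $v_l$. So
our path contains no edge of $S_l$.

We now work in $S_k$, with $A$ as in (i). Put $u'=g\inv u$. By (i),
$$
s_{u'}(w)=g\inv s_u(w) g=\theta_Z(w)s_u(w) \qquad (w \in A).
$$
So $u' \ne u$, and the section $s_{u'}$ fixes both $u$ and $u'$. It is
therefore the section of every edge of the segment $[u,u']$. Each of these
edges has a twisted orientation. The origin of a twisted orientation is not
an interior vertex of the segment, by (N3), and is not $u'$, by (N2). Hence
the segment is a single edge $e$ with origin $u$. This edge is twisted, its
reverse is not, and $\theta_e=\theta_Z$ on $A$. As $e$ does not depend on
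$A$, the last equality holds on all letters other than $h^{\pm1},k^{\pm1}$.

The same argument for $k\inv$ shows that $[v,gv]$, and hence $[v,g\inv v]$,
contains exactly one edge of $S_{k\inv}$. Finally, by \eqref{Origin} the
nontrivial group $\theta_e(A)=\theta_Z(A)$ fixes the images in $S_{k\inv}$ of
both $v$ and the origin of $e$ in $S$. These images must coincide. So no edge
of the path precedes $e$.
\end{proof}

A {\it flower} is a family $(Z_k)$ of edges $Z_k \in \cZ_k$ of $S$, indexed
by all letters, which have a common origin and for which the $\theta_{Z_k}$
are restrictions of a single homomorphism $\theta : F_n \to F$. The common
origin is the {\it base} of the flower.

Each $Z \in \cZ_h$ is the $h$-th member of exactly one flower. Indeed, by
(N3) a member of $\cZ_k$ is determined by its origin and by the restriction
of its homomorphism to any one coordinate factor of rank three. This gives
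uniqueness. For existence, write $Z[k]$ for the edge $e$ of Lemma
\ref{Petal}(iii). By the same remark, $Z[k][l]=Z[l]$ whenever
$l \ne h^{\pm1},k^{\pm1}$, and $Z[k][h\inv]$ does not depend on $k$. The
edges $Z$, $Z[k]$ and $Z[k][h\inv]$ form the required flower.

Let $r$ be the number of $F$-orbits of flowers. Choose a flower in each
orbit, with base $v^i$ and homomorphism $\theta_i$ $(1 \le i \le r)$. For
$x \in \cX$, the path from $v^i$ to $\theta_i(x)\inv v^i$ projects to a
closed path $P_{i,x}$ in the graph $Q=S/F$. We call it a {\it petal}. By
Lemma \ref{Petal}, it has length one or two, begins with the edge $Z_x$ of
the flower, and ends with the reverse of $Z_{x\inv}$. The same lemma shows
that an edge of $P_{i,x}$ determines both $x$ and $i$. Thus every unoriented
edge of $Q$ is traversed exactly once, by exactly one petal.

\begin{Lem} \label{LengthOne}
Every petal has length one.
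\end{Lem}

\begin{proof}
Let $V_i \le H_1(F)$ be the image of $\theta_i(F_n)$. The petals are linearly
independent in $H_1(Q)$. So the $V_i$ are nonzero, their sum $V$ is direct,
and $V$ embeds in $H_1(Q)$.

For a letter $k$, the graph $S_k/F$ has one vertex and $r$ loops, by Lemma
\ref{Petal}. Translate the flowers so that their bases have the same image
$u$ in $S_k$. Then $F=G_u * \str{\theta_1(k),\ldots,\theta_r(k)}$, and $G_u$
contains $\theta_i(y)$ for all letters $y \ne k^{\pm1}$. By Lemma
\ref{Petal}(i), $\rho(\lambda_k(y))$ preserves each $V_i$ and acts trivially
on $H_1(F)/V$. Hence so does the whole group $\rho(\Gamma)$.

Suppose that $P_{j,x}$ has length two, and let $\gamma \in \Gamma$ be a
$3$-cycle on $\cX$ which moves $x$. By \eqref{Natural}, $\rho(\gamma)$
preserves $S$ and permutes the orbits of flowers. As it preserves each $V_i$,
it preserves each orbit. So it acts on $Q$, fixing the images of the bases
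and taking $P_{i,y}$ to $P_{i,\gamma y}$.

Let $Q'$ be obtained from $Q$ by deleting the petals of length one and
folding each petal of length two onto a single edge. Then $\rho(\gamma)$ acts
on $Q'$, and \eqref{Homology} gives an exact sequence
$$
0 \to \bigoplus_{v \in Q} H_1(G_v) \to H_1(F)/V \to H_1(Q') \to 0.
$$
So $\rho(\gamma)$ acts trivially on $H_1(Q')$ and fixes each vertex with
$G_v \ne 1$. A vertex with $G_v=1$ which is not a base has valence at least
three in $Q$. It is therefore the middle vertex of at least two petals, and
has valence at least two in $Q'$. By Lemma \ref{NoPerm}(i), $\rho(\gamma)$ is
the identity on $Q'$. But it moves the edge coming from $P_{j,x}$, a
contradiction.
\end{proof}

\begin{Th} \label{Main}
Let $n \ge 7$ and let $F$ be a free group of finite rank $m$. Every unipotent
homomorphism $\rho : \saut{F_n} \to \out F$ is diagonal. In particular, if
$m \le 2^{n-2}-2$, then every homomorphism $\saut{F_n} \to \out F$ is
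diagonal.
\end{Th}

\begin{proof}
If $m \le 1$, a unipotent homomorphism is trivial. Let $m \ge 2$. By Lemma
\ref{LengthOne}, all edges of $Q$ are loops, so $Q$ has a single vertex. We
may therefore assume that the chosen flowers have a common base $v$ (if
$r=0$, then $S$ is a point $v$). The $nr$ loops of $Q$ lift to the edges from
$v$ to $\theta_i(x)\inv v$. By Bass--Serre theory the $\theta_i$ are
injective, and
\begin{equation} \label{Decomposition}
F=B * \theta_1(F_n) * \cdots * \theta_r(F_n), \qquad B=G_v.
\end{equation}
Consider a Nielsen automorphism $\lambda_k(y)$, and let $u=v_k$. The lift
$s_u(y)$ of $\rho(\lambda_k(y))$ centralizes $G_u$, which contains $B$ and
all $\theta_i(l)$ with $l \ne k^{\pm1}$. By Lemma \ref{Petal}(i) it takes
$\theta_i(k)$ to $\theta_i(ky)$. So $\rho$ agrees on a generating set of
$\Gamma$ with the diagonal homomorphism defined by \eqref{Decomposition}.

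The second statement follows from the first and Lemma \ref{Dimension}.
\end{proof}

\begin{Cor} \label{FullGroups}
Let $n \ge 7$ and $m \le 2^{n-2}-2$.

{\rm (i)} Every homomorphism $\rho : \aut{F_n} \to \out{F_m}$ has the form
$$
\rho(\varphi)=\delta(\varphi)\,\iota^{(1-\det\varphi)/2},
$$
where $\delta$ is diagonal, $\iota^2=1$, and $\iota$ commutes with the image
of $\delta$.

{\rm (ii)} A homomorphism $\out{F_n} \to \out{F_m}$ either has image of order
at most two, or is induced by an isomorphism $F_n \to F_m$.
\end{Cor}

\begin{proof}
We may assume that $m \ge 2$.

(i) Let $\delta$ be the diagonal homomorphism of $\aut{F_n}$ defined by
\eqref{Decomposition}. Take an involution $\varepsilon$ of determinant $-1$
and put $\iota=\delta(\varepsilon)\inv\rho(\varepsilon)$. This element
centralizes $\rho(\Gamma)$. By \eqref{Natural} it preserves $S$, and a lift
$\Phi$ of $\iota$ fixing $v$ permutes the flowers based at $v$. Thus
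\begin{equation} \label{Centralizer}
\Phi(B)=B, \qquad \Phi(\theta_i(w))=b_i\theta_{\pi(i)}(w)b_i\inv
\quad (w \in F_n)
\end{equation}
for some $b_i \in B$ and some permutation $\pi$. Such an automorphism
commutes with every $\delta(\varphi)$. In particular $\iota$ commutes with
$\delta(\varepsilon)$, whence $\iota^2=1$.

(ii) Apply (i) to the composition with $\aut{F_n} \to \out{F_n}$. If $r=0$,
the image has order at most two. If $r \ge 1$, the diagonal image of
conjugation by $x_1$ has to be an inner automorphism, necessarily conjugation
by $\theta_1(x_1)$. This forces $r=1$ and $B=1$. Then $\iota=1$ by
\eqref{Centralizer}.
\end{proof}

\begin{Cor} \label{AutTarget}
Theorem {\rm\ref{Main}} also holds for homomorphisms
$\rho : \saut{F_n} \to \aut F$.
\end{Cor}

\begin{proof}
Extend $\rho$ to an action $\rho^+$ on $F^+=F * \str{a,b}$ which fixes the
new free generators $a$ and $b$. By Theorem \ref{Main}, $\rho^+$ agrees up to
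inner automorphisms with the diagonal action $\delta$ for some decomposition
$F^+=B * F^{(1)} * \cdots * F^{(r)}$.

Let $c$ be one of $a,b,ab$. Its conjugacy class is $\delta$-invariant. It is
not conjugate into any $F^{(i)}$, since its homology class is nonzero and
invariant. If its cyclically reduced form in the free product had at least
two syllables, then the syllables from some $F^{(i)}$ would form a finite
nonempty $\Gamma$-invariant subset of $F_n \setminus \{1\}$. No such subset
exists. So $c$ is conjugate into $B$.

By Serre's lemma we may conjugate the decomposition so that $a,b \in B$. Now
$\rho^+(\gamma)$ and $\delta(\gamma)$ differ by an inner automorphism fixing
$a$ and $b$, so they are equal. By the Kurosh theorem $\str{a,b}$ is a free
factor of $B$. Factoring out its normal closure in $F^+$, we obtain the
required decomposition of $F$.
\end{proof}

We conclude with free groups of infinite rank. Given an infinite basis $\cB$
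of a free group $F$, let $\mathrm{Aut}_\cB(F)$ be the group of automorphisms
which move only finitely many elements of $\cB$; these are the $\cB$-finitary
automorphisms of \cite{To2}. It is the union of the groups $\aut{\str\cX}$
over the finite sets $\cX \subset \cB$. Let $\mathrm{SAut}_\cB(F)$ be the
union of the groups $\saut{\str\cX}$.

\begin{Cor}
Let $F$ and $F'$ be free groups with infinite bases $\cB$ and $\cC$, and let
$\rho : \mathrm{SAut}_\cB(F) \to \mathrm{Aut}_\cC(F')$ be a homomorphism.
There is an integer $r \ge 0$ such that for every finite $\cX \subset \cB$
the restriction of $\rho$ to $\saut{\str\cX}$ is diagonal of multiplicity
$r$. In particular, $\rho$ is trivial or injective.
\end{Cor}

\begin{proof}
Let $\lambda$ be a Nielsen automorphism and let $r$ be the rank of
$\rho(\lambda)-1$ on $H_1(F')$. This number is finite and does not depend on
$\lambda$. Enlarging $\cX$, we may assume that $n=|\cX|$ satisfies $n \ge 7$
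and $(n-1)r<2^{n-2}-1$. The group $\saut{\str\cX}$ is finitely generated, so
its image lies in $\aut{\str{\cC_0}}$ for some finite $\cC_0 \subset \cC$. In
the representation on $H_1(\str{\cC_0})$, at most $(n-1)r$ of the characters
of Lemma \ref{Dimension} are nontrivial. Hence the Nielsen automorphisms act
unipotently, and the restriction is diagonal by Corollary \ref{AutTarget}.
Its multiplicity is the rank of $\rho(\lambda)-1$, which is $r$.
\end{proof}

\end{document}
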